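\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\ba}{\mathbb A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\SSS}{\mathfrak S}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Degrees and genera of non-singular curves\\ on a fixed K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,h)$ be a polarized complex K3 surface of Picard number $\rho\ge 6$.
Excluding finitely many Picard lattices, we prove a local-global principle
for the degrees and genera of non-singular curves on $X$, for all genera at
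once. For $\rho\ge 9$, we also give an asymptotic formula for the number of
non-singular rational curves of each large degree.
\end{abstract}

\section{Introduction}
\label{introduction}

The question of which degrees $d$ and genera $g$ occur for non-singular
curves goes back to Halphen. Gruson and Peskine \cite{GP} (1982) answered it
for $\mathbb P^3$ by constructing curves on cubic and singular quartic
surfaces. Mori \cite{Mor} (1984) found the pairs $(d,g)$ which occur on
{\it some} non-singular quartic, and Knutsen \cite{Knu} (2002) did the same
for K3 surfaces of any degree. In these two results the K3 surface depends
on $(d,g)$.

For a {\it fixed} K3 surface $X$, the answer depends on the set $P(X)$ of
classes of its non-singular rational curves, because these classes are the
walls of the nef cone. In \cite{Nik2} (2011), Nikulin used Niemeier lattices
to describe the curves of degree zero for a nef class, together with finite
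symplectic groups. Recent work \cite{RS}, \cite{DR} bounds the number of
curves of a given degree as the surface varies. At the other end, Baragar
\cite{Bar} (2003) and Dolgachev \cite{Dol} (2016) counted the curves of degree
at most $T$ in an orbit of $\Aut X$. Such counts do not tell which degrees
occur. The difficulty is that, when $P(X)\ne\emptyset$ and the Picard number
$\rho$ is at least $3$, the group $\Aut X$ has infinite index in the
orthogonal group of the Picard lattice $S_X$.

In this paper, we solve the problem for $\rho\ge6$, outside a finite set of
Picard lattices and up to finitely many pairs $(d,g)$ for each polarization
$h$. {\it The surface $X$ has a non-singular irreducible curve of degree $d$
and genus $g$ if and only if $S_X$ has an element of degree $d$ and square
$2g-2$, primitive if $g=1$.} When $d^2-(2g-2)h^2$ is large, it is enough to
have such elements over all $\bz_p$. For $\rho\ge14$, it follows that
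{\it every genus from $0$ to $d^2/(2h^2)-\mathrm{const}$ occurs in every
degree $d\in h\cdot S_X$.} See Theorems \ref{th:main} and \ref{th:cor}.

For $\rho\ge 9$, we prove more about $g=0$. {\it The number of non-singular
rational curves of degree exactly $d$ is $(\SSS(d)+o(1))\,d^{\delta-1}$},
where $\delta$ is the critical exponent of $\Aut X$ and $\SSS$ is a singular
series. No degrees are excluded. See Theorem \ref{th:count}.

Several ideas come from the arithmetic of sphere packings. Finding the values
of a quadratic polynomial inside a thin orbit is due to Sarnak \cite{Sar},
and Kontorovich \cite{Kon} used this to prove the local-global principle for
Soddy packings. The circle method with bilinear forms on thin orbits is due
to Bourgain and Kontorovich \cite{BK}, who obtain almost all admissible
integers. Statements about elliptic fibrations which hold for $\rho\ge6$
outside a finite set of lattices were proved by Nikulin \cite{Nik3}.

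In Sect. \ref{sec:forms}, we recall what we need about quadratic forms.

In Sect. \ref{sec:large}, we study Picard lattices of large determinant and
define the finite exceptional set.

In Sect. \ref{sec:genera}, we prove the local-global principle.

In Sect. \ref{sec:count}, we count non-singular rational curves.

\section{Representations by quadratic forms, according to Siegel, Kneser
and Malyshev}
\label{sec:forms}

All lattices are even and non-degenerate. A {\it root} is an element with
square $-2$. For a lattice $K$, we write $K^\ast$ for its dual,
$K_p=K\otimes\bz_p$ and $\widehat K=\prod_pK_p$. We denote by $\ba$ and
$\ba_f$ the adeles and the finite adeles of $\bq$, and by $\Spin(\widehat K)$
the stabilizer of $\widehat K$ in $\Spin(K\otimes\ba_f)$. For
$\varphi\in\Spin(K\otimes\ba_f)$, the lattice with completions
$\varphi_pK_p$ is denoted by $\varphi K$.

Throughout, $S$ is a hyperbolic lattice of rank $\rho=n+1$ with
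$6\le\rho\le20$, and $D=|\det S|$. We fix one half of its light cone and
call it positive.

\begin{theorem} (Strong approximation; see \cite[\S104]{OM}.)
Let $M\ge1$. Any $\varphi\in\Spin(S\otimes\ba_f)$ can be written as
$\gamma^{-1}\kappa$, where $\gamma\in\Spin(S\otimes\bq)$ and
$\kappa\in\Spin(\widehat S)$ acts trivially on $S/MS$.
\label{th:sa}
\end{theorem}

Such a $\gamma$ preserves the positive cone.

\begin{proposition} Let $m\in2\bz$, and let $\Sigma$ be a finite set of
primes containing those dividing $2D$. For $p\in\Sigma$, let
$0\ne x_p\in S_p$ have square $m$. Then there is $x\in S$ with $x^2=m$ which
is arbitrarily close to $x_p$ for $p\in\Sigma$, is primitive in $S_p$ for
$p\notin\Sigma$, and lies in the closed positive cone if $m\ge0$.
\label{prop:sa}
\end{proposition}

\begin{proof} The space $S\otimes\bq$ is isotropic. Thus it has an element
$x_0\ne0$ with square $m$, which we take in the closed positive cone if
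$m\ge0$. For $p\notin\Sigma$, choose a primitive $x_p\in S_p$ with square $m$,
equal to $x_0$ for almost all $p$. The space $x_0^\perp$ contains a
non-degenerate subspace of dimension $3$, so all $p$-adic spinor norms occur
in the stabilizer of $x_0$. By Witt's theorem, $(x_p)=\varphi x_0$ for some
$\varphi\in\Spin(S\otimes\ba_f)$. Apply Theorem \ref{th:sa} to
$\varphi^{-1}$ and put $x=\gamma x_0=\kappa\varphi x_0$.
\end{proof}

\begin{theorem} (Siegel's mean value formula; see \cite{Kne}, \cite{Weil}.)
Let $V$ be a non-degenerate quadratic space over $\bq$ with $\dim V\ge4$.
Let $Y$ be a quadric $x^2=a\ne0$ such that $Y(\br)$ is connected. Give
$Y(\ba)$ the measure defined by the form $dx/d(x^2/2)$. Then, for an
integrable function $f\ge0$ on $Y(\ba)$, the mean value of
$\sum_{x\in Y(\bq)}f(\varphi^{-1}x)$ over
$\varphi\in\Spin(V)\backslash\Spin(V\otimes\ba)$ is $\int_{Y(\ba)}f$.
\label{th:siegel}
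\end{theorem}

Let $K$ be a lattice of rank at least $4$, let $Y$ be the quadric $x^2=-2$,
and normalize $dx$ by a basis of $K$. The measure on $Y(\br)$ is
$|\det K|^{-1/2}$ times the standard one. The volume of $Y\cap K_p$ is the
density of the values of $x^2/2$ at $-1$. This density is constant on
$-(\bz_p^\ast)^2$, a set of measure at least $1/8$. Thus it is at most $8$.
For $p\nmid 2\det K$, counting solutions modulo $p$ gives the bound
$1+p^{-2}$. Therefore
\begin{equation}
|\det K|^{-1/2}\prod_p\vol(Y\cap K_p)\ll|\det K|^{-1/3}
\label{rootdens}
\end{equation}
with an absolute constant.

The next statement is a form of the classical theorem on quaternary and
larger definite forms; compare \cite[Theorem 4.9]{CO}.

\begin{proposition} Let $L$ be a negative definite lattice of rank $l\ge4$,
and $\Sigma$ a finite set of primes containing those dividing $2\det L$.
Let $k\ge1$ and $\nu\ge0$. There is $a_0>0$ with the following property.
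Suppose that $u\in L^\ast$ and $b\in\bz$ satisfy:

(1) $u\notin p^{\nu+1}L_p^\ast$ and $p^{2\nu+1}\mid b$ for all $p\in\Sigma$;

(2) $u\notin pL_p^\ast$ for all $p\notin\Sigma$ dividing $k$;

(3) $u^2+2kb\le -a_0$.

\noindent
Then $u\cdot\lambda+k\lambda^2/2=b$ for some $\lambda\in L$.
\label{prop:rep}
\end{proposition}

\begin{proof} Put $a=-u^2-2kb$. We look for an element with square $-a$ in
$u+kL$, which is one of finitely many cosets. By Kloosterman's method with
congruence conditions \cite{Mal}, the number of solutions is
$$
C a^{l/2-1}\prod_p\alpha_p+O(a^{l/2-1-\eta}),\qquad C,\eta>0,
$$
where $\alpha_p$ is the $p$-adic density of solutions of our equation.

For $p\in\Sigma$, Hensel's lemma and (1) give a solution
$\lambda\in p^{\nu+1}L_p$. The gradient $u+k\lambda$ there is not divisible
by $p^{\nu+1}$, so $\alpha_p$ is bounded below in terms of $p$, $\nu$ and $l$.
For the primes in (2), the equation is linear modulo $p$ and $\alpha_p=1$.
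For the other primes, the non-singular solutions modulo $p$ give
$\alpha_p\ge1-p^{-2}$ if $p\nmid a$, and $\alpha_p\ge1-p^{-1}$ if $p\mid a$.
Thus $\prod\alpha_p\gg a^{-\eta/2}$, and the main term dominates.
\end{proof}

\section{Picard lattices of large determinant}
\label{sec:large}

Now $S=S_X$ is the Picard lattice of a projective complex K3 surface $X$.
Let $\Hh=\{\xi\in S\otimes\br\ |\ \xi^2=1,\ \xi\text{ positive}\}$ be its
$n$-dimensional hyperbolic space. Let $G\subset O(S)$ be the subgroup
preserving $\Hh$, and $G(M)$ the kernel of its action on $S/MS$. The
{\it mirrors} $r^\perp$ of the roots $r$ cut $\Hh$ into chambers. One of them,
$\M$, is given by the nef cone, and $P=P(X)$ is its set of simple roots.
We have $G=\Gamma\ltimes W$, where $W$ is generated by the reflections in
roots and $\Gamma$ is the stabilizer of $\M$. By the Torelli theorem,
$\Gamma$ contains the image of $\Aut X$ with finite index. Let $\delta$ be
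the critical exponent of $\Gamma$.

We call $z\in S$ {\it good} in each of the following cases: $z\in P$;
$z$ is nef, primitive and isotropic; $z$ is nef, $z^2>0$, and there is no
$E\in S$ with $E^2=0$ and $E\cdot z=1$. A good element is the class of a
non-singular irreducible curve of genus $z^2/2+1$ (see \cite{SD} and
\cite[Chs. 2, 8]{Huy}). The group $\Gamma$ preserves the set of good elements.

\begin{proposition} There is an absolute constant $D_0$ such that the
following holds if $D>D_0$.

(a) There is a nef primitive isotropic $e\in S$ which is orthogonal to no root.

(b) Let $x\in S$ lie in the open positive cone, and let $M\ge1$. Then the
positive cone contains $z\in S\cap\Spin(\widehat S)x$ such that
$z\equiv x\bmod MS$ and no $E\in S$ has $E^2=0$, $E\cdot z=1$.

(c) $\Gamma\cdot G(M)=G$ for all $M\ge1$.

(d) $\delta>\rho-9/4$.
\label{prop:large}
\end{proposition}

\begin{proof} (a) Let $N$ be the exponent of $S^\ast/S$, so that
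$N\ge D^{1/20}$. The products of elements of $S^\ast$ generate $N^{-1}\bz$.
We have $2y\cdot y'=(y+y')^2-y^2-{y'}^2$. Using this on each primary part
of $S^\ast/S$, we find $y\in S^\ast$ such that $y^2$ has denominator at
least $N/2$. Adding an element of $S$, we can assume that $y^2<0$. Then
$y^\perp$ is indefinite of dimension at least $5$. By Meyer's theorem, it
contains a primitive isotropic $e_0\in S$. The lattice $K=e_0^\perp/\bz e_0$
is negative definite of rank at least $4$, and $y$ gives an element of
$K^\ast$ with the same square. Thus $|\det K|\ge N/2$.

By Theorem \ref{th:siegel} and \eqref{rootdens}, for large $D$ there is
$\varphi\in\Spin(K\otimes\ba_f)$ such that $\varphi K$ has no roots.
Identify $K\otimes\bq$ with the orthogonal complement of a rational
hyperbolic plane containing $e_0$, and let $\varphi$ act trivially on this
plane. Then $e_0$ is primitive in $\varphi S$ and is orthogonal to no root
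of $\varphi S$. Write $\varphi=\gamma^{-1}\kappa$ as in Theorem \ref{th:sa}.
Since $\gamma\varphi S=S$, the element $\gamma e_0\in S$ has the same
properties in $S$. It becomes nef after applying an element of $\pm W$.

(b) Put $m=x^2$ and $Y=\{E\ |\ E^2=0,\ E\cdot x=1\}$. The map
$E\mapsto E-x/m$ identifies $Y$ with the quadric of square $-1/m$ in
$x^\perp$. We use the form $dE/(d(E\cdot x)\,d(E^2/2))$, with $dE$ normalized
by $S$. It is a rational multiple of the form in Theorem \ref{th:siegel},
so it gives the same measure on $Y(\ba)$. The volume of $Y(\br)$ is
$O(D^{-1/2}m^{-(n-1)/2})$.

The Gram determinant of $x$ and $E$ is $-1$, so $Y$ is smooth modulo every
$p$. It is a hypersurface of degree at most $2$ in an affine hyperplane.
Thus $\vol(Y\cap S_p)\le2$, and this volume is at most $1+p^{-2}$ for
$p\nmid2mD$. The product of all the volumes is $O(D^{-1/3})$, uniformly in
$m$. By Theorem \ref{th:siegel}, for large $D$ there is
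$\varphi\in\Spin(x^\perp\otimes\ba_f)$ with $Y\cap\varphi S=\emptyset$.
Write $\varphi=\gamma^{-1}\kappa$ and take $z=\gamma x=\kappa x$.

(c) Let $\psi(\xi)$ be the minimum of $1$ and the distance from $\xi$ to the
union of all mirrors. It is $G$-invariant and $1$-Lipschitz. Let $\epsilon$
be the proportion of the volume of $G\backslash\Hh$ where $\psi<1$. It is at
most the mean number of roots $r$ with $|\xi\cdot r|\le\sqrt2\sinh1$.
By Theorems \ref{th:sa}, \ref{th:siegel} and \eqref{rootdens}, we have
$\epsilon\ll D^{-1/3}$.

Suppose that $\Gamma\cdot G(M)\ne G$. Then $G(M)$ has at least two orbits on
the set of chambers. Let $A_1$ and $A_2$ be the unions of the chambers in two
of these orbits. Some element of $G$ maps $A_1$ to $A_2$, and $\psi$ vanishes
on the mirrors. Thus $f=\psi\,(1_{A_1}-1_{A_2})$ is a Lipschitz function with
mean zero on $G(M)\backslash\Hh$, and
$$
\int|\nabla f|^2\le\frac{\epsilon}{1-\epsilon}\int f^2 .
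$$
By Burger and Sarnak \cite{BS}, the non-zero spectrum of the Laplacian on a
congruence quotient of $\Hh$ is at least $(2n-3)/4$. For large $D$, this is
a contradiction.

(d) The function $\psi\,1_\M$ on $\Gamma\backslash\Hh$ satisfies the same
inequality. Thus the bottom of the spectrum of $\Gamma\backslash\Hh$ is
$O(D^{-1/3})$. By \cite{Sul2}, it equals $\delta(n-1-\delta)$ if
$\delta\ge(n-1)/2$, and $(n-1)^2/4$ otherwise. Hence $\delta$ tends to
$n-1=\rho-2$ as $D\to\infty$.
\end{proof}

We {\it denote by $\E$ the finite set of isomorphism classes of even
hyperbolic lattices with $6\le\rho\le20$ and $D\le D_0$.} From now on,
$S\notin\E$.

\begin{proposition} Let $x\in S$ be a root, or a primitive isotropic element
of the closed positive cone, or an element of the open positive cone.
For any $M\ge1$, there is a good $z\in S\cap O(\widehat S)x$ with
$z\equiv x\bmod MS$.
\label{prop:good}
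\end{proposition}

\begin{proof} If $x^2>0$, first replace $x$ by the element from Proposition
\ref{prop:large}(b). In all cases, we then have $x=wz'$ with $w\in W$ and
$z'$ good. By Proposition \ref{prop:large}(c), some $\gamma\in\Gamma$ is
congruent to $w$ modulo $M$. Take $z=\gamma z'$.
\end{proof}

\section{Degrees and genera of non-singular curves}
\label{sec:genera}

We fix an ample $h\in S$. The {\it degree} of $z$ is $z\cdot h$. For integers
$d>0$ and $g\ge0$, we put
$$
m=2g-2,\qquad \Delta=d^2-mh^2 .
$$
By the Hodge index theorem, $\Delta\ge0$ for any curve. We call $(d,g)$
{\it admissible} if, for every prime $p$, there is $x\in S_p$ with
$x\cdot h=d$ and $x^2=m$, which is primitive if $g=1$.

\begin{theorem} Let $X$ be a projective complex K3 surface with
$\rk S_X\ge6$ and $S_X\notin\E$, and let $h$ be ample. There is $\Delta_0$
such that, for all $(d,g)$ with $\Delta\ge\Delta_0$, the surface $X$ has a
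non-singular irreducible curve of degree $d$ and genus $g$ if and only if
$(d,g)$ is admissible.
\label{th:main}
\end{theorem}

\begin{proof} The condition is necessary, since the class of a non-singular
elliptic curve is primitive. Let us prove that it is sufficient.

Take $e$ from Proposition \ref{prop:large}(a). Put $c=e\cdot h$ and
$L=S\cap h^\perp\cap e^\perp$. The lattice $L$ is negative definite of rank
$\rho-2\ge4$. We write any vector as
$$
z=\alpha h+\beta e+z_L,\qquad \alpha=z\cdot e/c,
$$
with $z_L$ orthogonal to $h$ and $e$. If $z\in S$, then $z_L\in L^\ast$.
For $\lambda\in S\cap e^\perp$, the Eichler transvection
$$
\tau_{e,\lambda}(z)=z+(z\cdot e)\lambda-
\bigl(z\cdot\lambda+(z\cdot e)\lambda^2/2\bigr)e
$$
belongs to $G$ and fixes $e$. The effective roots are exactly those with
$r\cdot e>0$. Therefore $\tau_{e,\lambda}\in\Gamma$.

Since $G$ does not fix $e$, neither does $\Gamma$, by Proposition
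\ref{prop:large}(c). Choose $e'\in\Gamma e$ with $e'\ne e$, and
$\lambda'\in S\cap{e'}^\perp$ not proportional to $e'$. Then
$\tau=\tau_{e',\lambda'}$ lies in $\Gamma$, and $e$, $\tau e$ are linearly
independent. Let $\Sigma$ consist of the primes dividing $2cD\det L$ and the
primes modulo which $e$ and $\tau e$ are dependent. For $p\notin\Sigma$, we
have $S_p=(\bz_ph+\bz_pe)\oplus L_p$.

We use the following observation.

\medskip

$(\ast)$ {\it Arbitrarily close to any $x\in S_p$, there is $x'\in S_p$ with
the same degree and square, and with $x'_L\ne0$.}

\medskip

Indeed, let $w$ be the projection of $x$ to $h^\perp\otimes\bq_p$. It is not
an isolated point of the quadric of vectors with square $w^2$ in this space.
For $w\ne0$ it is a smooth point, and for $w=0$ we use that a $p$-adic space
of dimension at least $5$ is isotropic. On the other hand, at most two points
of the quadric are orthogonal to $L$.

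Suppose that the theorem is false. Then there are admissible pairs
$(d_i,g_i)$ with $\Delta_i\to\infty$ which are not realized by good elements.
In particular, $d_i\to\infty$. Passing to a subsequence, we can assume that
$m_i$ is constant or tends to infinity, and that for each $p\in\Sigma$ the
local solutions converge to some $x_p\in S_p$. By $(\ast)$, we can move $x_p$
slightly so that $(x_p)_L\ne0$. We still have
$$
d_i\to x_p\cdot h,\qquad m_i\to x_p^2\qquad\text{in }\bz_p,
$$
and $x_p$ is primitive if all $m_i=0$. Choose $\nu$ such that
$(x_p)_L\notin p^{\nu+1}L_p^\ast$ for all $p\in\Sigma$, and put
$M=c\prod_{p\in\Sigma}p^{2\nu+1}$. We call $z\in S$ {\it close} if
$z-x_p\in MS_p$ for all $p\in\Sigma$. For large $i$, all close $z$ satisfy
\begin{equation}
z_L\notin p^{\nu+1}L_p^\ast\ \ (p\in\Sigma),\qquad
z\cdot h\equiv d_i,\quad z^2/2\equiv m_i/2\pmod M.
\label{close}
\end{equation}

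\medskip

{\bf Case 1: $m_i=m$ is constant.} By Proposition \ref{prop:sa}, there is a
close $x\in S$ with $x^2=m$ which is primitive outside $\Sigma$ and satisfies
the assumptions of Proposition \ref{prop:good}. The quadric has dimension
$\rho-1>3$, so we can take $x$ outside the span of $e,e',\lambda'$. Choose an
integral linear form $\ell$ which vanishes on $e,e',\lambda'$ and has
$\ell(x)\ne0$. Proposition \ref{prop:good}, applied with a large multiple of
$M$, gives a good close $z_0$ with $z_0^2=m$ and $\ell(z_0)\ne0$, which is
primitive outside $\Sigma$.

Choose an integer $t\equiv0\bmod M$ with the following residues at the primes
$p\notin\Sigma$ dividing $\ell(z_0)$. We take $t\equiv1\bmod p$ if $z_0$ is a
multiple of $e$ modulo $p$, and $t\equiv0\bmod p$ otherwise. The entries of
$\tau^t=\tau_{e',t\lambda'}$ are integral polynomials in $t$. Thus
$z=\tau^tz_0$ is good and close. Moreover, {\it $z$ is not a multiple of $e$
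modulo any $p\notin\Sigma$.} For $p\mid\ell(z_0)$, this follows from the
choice of $t$ and $\Sigma$. For other $p$, it follows from
$\ell(z)=\ell(z_0)$.

Put $k=z\cdot e$. We have $k>0$, because $z$ is not proportional to $e$ and
$e$ is orthogonal to no root. If $p\notin\Sigma$ divides $k$, then
$z\equiv\beta e+z_L\bmod p$, so that $z_L\notin pL_p^\ast$. By \eqref{close},
Proposition \ref{prop:rep} applies to $u=z_L$ and $b=(z\cdot h-d_i)/c$ for
large $i$. It gives $\lambda\in L$ such that
$$
\tau_{e,\lambda}(z)\cdot h=z\cdot h-c\,(z_L\cdot\lambda+k\lambda^2/2)=d_i .
$$
The element $\tau_{e,\lambda}(z)$ is good and has square $m$. This is a
contradiction.

\medskip

{\bf Case 2: $m_i\to\infty$.} We take $i$ large and omit it from the
notation. Fix $x\in S$ with $x-x_p\in Mc^2S_p$ for $p\in\Sigma$. Then
$d\equiv x\cdot h\bmod Mc^2$. The Gram determinant of $h,e$ is $-c^2$.
Therefore, for any $k\equiv x\cdot e\bmod Mc^2$, there is
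$z_0\in x+M(\bz h+\bz e)$ with $z_0\cdot h=d$ and $z_0\cdot e=k$. It is close.

For $\lambda\in L$, the equation $(z_0+\lambda)^2=m$ reads
$x_L\cdot\lambda+\lambda^2/2=b$, where $b=(m-z_0^2)/2$. With $\alpha=k/c$, we
have $x_L^2+2b=-a(\alpha)$, where
$$
a(\alpha)=2\alpha d-h^2\alpha^2-m
=\frac{\Delta}{h^2}-h^2\Bigl(\alpha-\frac{d}{h^2}\Bigr)^2 .
$$
Let $a_0$ be the constant of Proposition \ref{prop:rep} for this equation.
The possible $\alpha$ form a progression with the fixed step $s=Mc$. Choose
the smallest of them for which $k\ge2$ and $a(\alpha)\ge a_0$. Since $d$ and
$\Delta$ are large, the term in $(d/h^2-s,\,d/h^2]$ has these properties.
Thus $\alpha\le d/h^2$. By \eqref{close} and Proposition \ref{prop:rep}, we
obtain
$$
z=\alpha h+\beta e+z_L\in S,\qquad z\cdot h=d,\quad z^2=m,\quad
z_L^2=-a(\alpha),\quad \beta\ge0 .
$$
We show that $z$ is good, which is the required contradiction.

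First suppose that $m>2k^2$. Let $r\in S$ have $r^2\in\{0,-2\}$ and
$j=r\cdot e>0$. The element $jz-kr$ is orthogonal to $e$, so its square is
non-positive. This gives
$$
z\cdot r\ge\frac{j^2m+k^2r^2}{2jk}.
$$
The right side is positive if $r^2=-2$, and is greater than $k$ if $r^2=0$.
The isotropic elements orthogonal to $e$ are multiples of $e$, and
$z\cdot e=k\ge2$. Thus $z$ is good.

Now suppose that $m\le2k^2$. Then $\alpha$ is large, and its minimality gives
$a(\alpha-s)<a_0$. Hence $a(\alpha)\le a_0+2ds$, and
$$
2\alpha d=m+h^2\alpha^2+a(\alpha)\le(2c^2+h^2)\alpha^2+a_0+2ds .
$$
It follows that $d\ll\alpha$ and $|z_L^2|\ll\alpha$. Let $r^2\in\{0,-2\}$ and
$r\cdot h>0$. Then $r\cdot e\ge0$ and $|r_L^2|\le(r\cdot h)^2/h^2+2$.
Therefore
\begin{equation}
z\cdot r\ge\bigl(\alpha-O(\sqrt\alpha)\bigr)\,r\cdot h\ge2,
\label{nearh}
\end{equation}
and $z$ is good again.
\end{proof}

\begin{theorem} Let $X$ and $h$ be as in Theorem \ref{th:main}.

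(a) For all but finitely many pairs $(d,g)$, the surface $X$ has a
non-singular irreducible curve of degree $d$ and genus $g$ if and only if
$S_X$ has an element of degree $d$ and square $2g-2$, primitive if $g=1$.

(b) If $\rk S_X\ge14$, such a curve exists for all positive
$d\in h\cdot S_X$ and all $g\ge0$ with $d^2-(2g-2)h^2\ge\Delta_0$.
\label{th:cor}
\end{theorem}

\begin{proof} (a) It remains to treat $0\le\Delta<\Delta_0$ with $d$ large.
Any element with this degree and square differs from $(d/h^2)h$ by a bounded
vector. It is good by the estimate \eqref{nearh}.

(b) The lattice $h^\perp\subset S_X$ has rank $\rho-1$ and is primitive in the
unimodular lattice $H^2(X,\bz)$. Thus its discriminant group has at most
$23-\rho$ generators \cite{Nik1}. For every $p$, the lattice $(h^\perp)_p$
then has a unimodular summand of rank at least $2\rho-24\ge4$. Hence it
contains a unimodular hyperbolic plane, which splits off $S_p$. Take any
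element of degree $d$ and replace its component in this plane by $(1,b)$,
$b\in\bz_p$. We obtain primitive elements of degree $d$ with any even square.
Thus $(d,g)$ is admissible.
\end{proof}

\section{The number of non-singular rational curves of a given degree}
\label{sec:count}

Let $N(d)$ be the number of non-singular rational curves of degree $d$ on
$X$.

\begin{theorem} Let $X$ be a projective complex K3 surface with
$\rho=\rk S_X\ge9$, $S_X\notin\E$ and $P(X)\ne\emptyset$, and let $h$ be
ample. There is a continuous function $\SSS\ge0$ on $\widehat\bz$ such that
$$
N(d)=\bigl(\SSS(d)+o(1)\bigr)\,d^{\delta-1}\qquad\text{as }d\to\infty .
$$
Here $\rho-9/4<\delta<\rho-2$, and $\SSS(d)$ is bounded below by a positive
constant on the set of $d$ for which $(d,0)$ is admissible.
\label{th:count}
\end{theorem}

The group $\Gamma$ has finitely many orbits on $P$ and is geometrically
finite (see \cite{Ste}, \cite{Kik}). It has infinite covolume, so
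$\delta<\rho-2$ by \cite{Sul1}. Put
$$
\omega=2\delta-(n-1),\qquad \sigma=\omega-\rho/2 .
$$
Proposition \ref{prop:large}(d) and $\rho\ge9$ give $\sigma>2$. Below, the
implied constants and the letter $C$ may depend on $X$ and $h$.

For $\xi\in\Hh$, we use the Euclidean norm $|x|_\xi^2=2(\xi\cdot x)^2-x^2$.
In orthonormal coordinates centered at $\xi$, we write $x=(t,w)$, where
$t=\xi\cdot x$, $w\in\br^n$ and $x^2=t^2-|w|^2$.

Let $Z$ be one of the two sets $\Gamma h$ and $P$. For $x\in Z$, the
{\it path from $\xi$ to $x$} is the segment from $\xi$ to $x/\sqrt{h^2}$ in
the first case, and the perpendicular from $\xi$ to the mirror $x^\perp$ in
the second. Its length is $\log|x|_\xi+O(1)$. For all $\xi$ and $T\ge1$,
\begin{equation}
\#\{x\in Z\ |\ |x|_\xi\le T\}\ll T^{n-1}.
\label{pack}
\end{equation}
For $\Gamma h$, this follows by comparing volumes. For different elements
$(t,w)$ and $(t',w')$ of $P$, the square of their difference is at most $-4$.
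Also $|t-t'|\ge\bigl||w|-|w'|\bigr|$. Hence the unit vectors $w/|w|$ and
$w'/|w'|$ are at distance at least $2/T$, which gives \eqref{pack}.

Let $\Omega_R$ be the $R$-neighborhood of the convex hull of
$\Gamma h/\sqrt{h^2}$ in $\Hh$. It is convex. By geometric finiteness,
$\Gamma\backslash\Omega_R$ has finite volume \cite{Bow}. {\it For every $R$
there is $R'$ such that all paths from points of $\Omega_R$ to elements of
$Z$ lie in $\Omega_{R'}$.} For $\Gamma h$, this is convexity. For $P$, every
mirror meets a fixed $\Omega_{R_0}$, and in a right-angled hyperbolic triangle
the vertex of the right angle is within distance $1$ of the opposite side.

The main estimate says that $Z$ does not concentrate in residue classes.
For $q\ge1$, let $F_{T,q}(\xi)$ be the number of pairs $(x,x')\in Z^2$ with
$|x|_\xi,|x'|_\xi\le T$ and $x\equiv x'\bmod qS$.

\begin{proposition} For fixed $R$ and all $1\le q\le T$,
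$$
\int_{\Gamma\backslash\Omega_R}F_{T,q}(\xi)\,d\xi\ll T^{2\delta}q^{-\omega}.
$$
\label{prop:flat}
\end{proposition}

\begin{proof} For $v\in S/qS$, let $f_T^v(\xi)$ be the number of $x\in Z$ in
the class $v$ with $|x|_\xi\le T$. Then $F_{T,q}=\sum_v(f_T^v)^2$. The
difference of two distinct elements of $Z$ has negative square. If they are
congruent modulo $q$, this square is at most $-2q^2$, so that
$|x-x'|_\xi\ge q$ for all $\xi$. Thus $f^v_{Cq}=O(1)$, and \eqref{pack} gives
\begin{equation}
\int_{\Gamma\backslash\Omega_{R'+1}}F_{Cq,q}\ll q^{n-1}.
\label{base}
\end{equation}

Let $\xi\in\Omega_R$ and $|x|_\xi\le T$. Going a distance at most $\log(T/q)$
along the path from $\xi$ to $x$, we reach a point of $\Omega_{R'}$ near which
$x$ has norm at most $Cq$. Let $I$ be the operator of integration over balls
of radius $\log(T/q)+1$. We obtain
$$
f_T^v\ll I\bigl(1_{\Omega_{R'+1}}f_{Cq}^v\bigr)\qquad\text{on }\Omega_R .
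$$
These functions are invariant under $\Gamma(q)=\Gamma\cap G(q)$. This group
also has critical exponent $\delta$. Thus the spectrum of
$\Gamma(q)\backslash\Hh$ starts at $\delta(n-1-\delta)$, and at distance $s$
all spherical functions of this spectrum are $O(\exp(-(n-1-\delta)s))$.
Therefore $I$ has norm $O((T/q)^\delta)$ on $L^2(\Gamma(q)\backslash\Hh)$,
uniformly in $q$. We take squares of norms, sum over $v$, and divide by
$[\Gamma:\Gamma(q)]$. By \eqref{base}, the result is
$O((T/q)^{2\delta}q^{n-1})$.
\end{proof}

Now let $T$ be large, and put $Z_\xi=\{x\in Z\ |\ T\le\xi\cdot x\le2T\}$.
We write $\ee(\theta)=\exp(2\pi i\theta)$. For a fixed $R$, chosen below,
define $A(\theta)$ and its coefficients $A_t$ by
$$
A(\theta)=\sum_{t\in\bz}A_t\,\ee(\theta t)=
\int_{\Gamma\backslash\Omega_R}\ \sum_{y\in(\Gamma h)_\xi}\ \sum_{r\in P_\xi}
\ee(\theta\,y\cdot r)\,d\xi .
$$
By Dirichlet's theorem, we can write $\theta=a/q+\beta$ with $(a,q)=1$,
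$q\le T$ and $|\beta|\le1/(qT)$. Put $B=1+|\beta|T^2$ and $Q=qB$. Then
$Q\le2T$.

\begin{proposition} We have $A(\theta)\ll T^{2\delta}Q^{-\sigma}$.
\label{prop:arcs}
\end{proposition}

\begin{proof} We use the double large sieve \cite[Lemma 2.4]{BI}. Take two
finite families of points in a Euclidean space, with $j$-th coordinates
bounded by $U_j$ and $V_j$ respectively. Then
$$
\Bigl|\sum_{u,v}\ee(\langle u,v\rangle)\Bigr|^2\ll
E_1E_2\prod_j(1+U_jV_j).
$$
Here $E_1$ counts pairs in the first family with all $|u_j-u'_j|\le1/(2V_j)$,
and $E_2$ is defined symmetrically.

We apply it for a fixed $\xi$ in dimension $2\rho$. The first $\rho$
coordinates of $y$ are its coordinates in a basis of $S$, reduced to $[0,q)$.
Those of $r$ are the fractional parts of the coordinates of $ar/q$ in the
dual basis. The last $\rho$ coordinates are the orthonormal coordinates of
$y$ and $\beta r$ at $\xi$, with signs chosen to give $\beta\,y\cdot r$.
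They are bounded by $3T$ and $3B/T$. Put $q'=q/(q,D)$. Let $E_Z(\xi)$ be the
number of pairs $x,x'\in Z_\xi$ with $x\equiv x'\bmod q'S$ and
$|x-x'|_\xi\le CT/B$. The double sum defining $A(\theta)$ is then
$$
\ll Q^{\rho/2}E_{\Gamma h}(\xi)^{1/2}E_P(\xi)^{1/2}.
$$
By the Cauchy--Schwarz inequality, it is enough to prove that
\begin{equation}
\int_{\Gamma\backslash\Omega_R}E_Z\ll T^{2\delta}Q^{-\omega}.
\label{energy}
\end{equation}

Let $x=(t,w)$, $x'=(t',w')$ be a pair counted by $E_Z(\xi)$. The angle $\phi$
between $w$ and $w'$ is $O(1/B)$. Put $s=\log B$ and
$\xi'=(\cosh s,\ \sinh s\cdot w/|w|)$. Since $B\le2T$, this point is within
bounded distance of the path from $\xi$ to $x$. We have
$$
\xi'\cdot x'=t'\exp(-s)+(t'-|w'|)\sinh s+|w'|(1-\cos\phi)\sinh s=O(T/B),
$$
and the same bound holds for $x$. Thus the pair is counted by $F_{CT/B,\,q'}$
on the unit ball around $\xi'$, and this ball lies in a fixed $\Omega_{R''}$.
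So $E_Z(\xi)$ is at most a constant times the integral of
$1_{\Omega_{R''}}F_{CT/B,\,q'}$ over the ball of radius $\log B+1$ around
$\xi$. This ball has volume $O(B^{n-1})$. Integrating over $\xi$ and using
Proposition \ref{prop:flat}, we obtain the bound
$B^{n-1}(T/B)^{2\delta}{q'}^{-\omega}$. This proves \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}] Put $T=\sqrt d$.

\medskip

{\bf Step 1: $A_t$ counts curves.} Let $r\in P$ have degree $t\in[d,2d]$.
Consider the set of $\xi\in\Hh$ for which $s_1=\xi\cdot h$ and $s_2=\xi\cdot r$
lie in $[T,2T]$. The projection of $\xi$ to the plane spanned by $h$ and $r$
has square
$$
\Phi=\frac{2ts_1s_2+2s_1^2-h^2s_2^2}{t^2+2h^2}=O(1).
$$
Thus the set is within bounded distance of the geodesic in this plane. Since
$s_1,s_2\in[T,2T]$, it is within bounded distance of the midpoint of the path
from $h/\sqrt{h^2}$ to $r$. We choose $R$ so that all these sets lie in
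$\Omega_R$. The volume of the set is
$$
J(t)=\frac{\vol(\mathbb S^{n-2})}{\sqrt{t^2+2h^2}}
\int_T^{2T}\!\!\int_T^{2T}\max(\Phi-1,0)^{(n-3)/2}\,ds_1\,ds_2 .
$$
Hence $J(t)=J_0(t/d)+o(1)$ uniformly, where $J_0$ is a positive Lipschitz
function on $[1,2]$. Unfolding the sum over $y\in\Gamma h$ gives
\begin{equation}
A_t=N(t)J(t)/|\Gamma_h|,\qquad d\le t\le2d,
\label{unfold}
\end{equation}
where $\Gamma_h$ is the finite stabilizer of $h$.

\medskip

{\bf Step 2: $N(t)$ varies slowly along progressions.} We have
$A_t=\int_0^1A(\theta)\ee(-\theta t)\,d\theta$. For an integer $Q_0$, the set
of $\theta$ with $Q\le Q_0$ has measure $O(Q_0^2/d)$. By Proposition
\ref{prop:arcs} and $\sigma>2$, summation over dyadic ranges gives
$$
\int_0^1|A(\theta)|\,d\theta\ll d^{\delta-1},\qquad
\int_{Q>Q_0}|A(\theta)|\,d\theta\ll d^{\delta-1}Q_0^{2-\sigma}.
$$
Let $M=Q_0!$ and $0<\eta<1$. Suppose that $t\equiv d\bmod M$ and
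$d\le t\le(1+\eta)d$. For $Q\le Q_0$, we have $q\mid M$, and so
$|\ee(-\theta t)-\ee(-\theta d)|\ll\eta Q_0$. With \eqref{unfold}, this gives
\begin{equation}
|N(t)-N(d)|\ll d^{\delta-1}\bigl(Q_0^{2-\sigma}+\eta Q_0+o(1)\bigr).
\label{slow}
\end{equation}

\medskip

{\bf Step 3: averaging.} Let $M\ge3$, so that $\Gamma(M)$ has no torsion.
For $r\in P$, the number of elements of $\Gamma(M)r$ of degree at most $d$ is
asymptotic to a constant times $d^\delta$. The constant is proportional to the
skinning size of $r$ (see \cite{OS}, and \cite[Theorem 1]{PP} for an arbitrary
base point). The skinning size is positive, and it is finite because
$\delta>1$ \cite[Remark 1.3 and Theorem 1.5]{OS}. The Patterson--Sullivan
density is $\Gamma$-invariant and $\Gamma(M)$ is normal in $\Gamma$. Thus the
constant is the same for all $\Gamma(M)$-orbits in $\Gamma r$.

Let $\widehat\Gamma$ be the closure of $\Gamma$ in $O(\widehat S)$. It follows
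that there is a measure $\mu$ on $\widehat S$ such that, for every residue
class $v$ of $S$,
$$
\#\{r\in P\cap v\ |\ r\cdot h\le d\}=\bigl(\mu(v)+o(1)\bigr)\,d^\delta/\delta .
$$
This measure is a sum, with positive coefficients, of the invariant
probability measures on the finitely many sets $\widehat\Gamma r$, $r\in P$.
Put
$$
\SSS_M(t)=M\,\mu\{x\ |\ x\cdot h\equiv t\bmod M\}.
$$
We average \eqref{slow} over $t$, let $d\to\infty$, and then let $\eta\to0$.
For $M=Q_0!$, we obtain
$$
\limsup_{d\to\infty}\bigl|N(d)d^{1-\delta}-\SSS_M(d)\bigr|\ll Q_0^{2-\sigma}.
$$
The functions $\SSS_M$ are periodic. Hence they converge uniformly, as
$Q_0\to\infty$, to a continuous function $\SSS$ on $\widehat\bz$. This proves
the asymptotic formula.

\medskip

{\bf Step 4: positivity.} Let $Y_p=\{x\in S_p\ |\ x^2=-2\}$ and
$\widehat Y=\prod_pY_p$. By Proposition \ref{prop:large}(c) and Theorem
\ref{th:sa}, the group $\widehat\Gamma$ contains the image of
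$\Spin(\widehat S)$. The group $\Spin(\widehat S)$ has finitely many orbits on
$\widehat Y$, and they are open. By Propositions \ref{prop:sa} and
\ref{prop:good}, the set $P$ meets each of them. Therefore $\mu$ is at least
a positive constant times the product of the measures $dx/d(x^2/2)$ on the
$Y_p$.

Let $t\in\widehat Y\cdot h$. Consider the numbers
$$
p^j\vol\{x\in Y_p\ |\ x\cdot h\equiv t\bmod p^j\},\qquad j\ge0 .
$$
By $(\ast)$, there is a point of $Y_p$ of degree $t$ which is not proportional
to $h$. The degree is a submersion there. Thus, for each $p$, these numbers
have a positive lower bound. For $p\nmid2Dh^2$, write $x=(t/h^2)h+w$ and count
the non-zero $w\in h^\perp$ modulo $p$ with the required square. This gives
the lower bound $1-O(p^{-2})$. Taking the product over $p$, we get
$\SSS(t)>0$. Since $\widehat Y\cdot h$ is compact and $\SSS$ is continuous,
the lower bound is uniform.
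\end{proof}

\begin{remark} {\rm Some exceptional set is necessary. There are K3 surfaces
with $\rho\ge6$ and finite automorphism group (see \cite{Nik3}). They have
finitely many non-singular rational curves, but roots of unbounded degree.
We have not listed $\E$, and our proof gives no explicit value of $\Delta_0$.
We make no claim for $\rho\le5$. The case $\rho=4$, $g=0$ is analogous to the
problem of curvatures in Apollonian circle packings, where congruences are not
the only obstruction \cite{HKRS}.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bar} A. Baragar, {\it Orbits of curves on certain K3 surfaces},
Compositio Math. 137 (2003), 115--134.

\bibitem{BI} E. Bombieri, H. Iwaniec, {\it On the order of
$\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa (4) 13 (1986), 449--472.

\bibitem{BK} J. Bourgain, A. Kontorovich, {\it On the local-global conjecture
for integral Apollonian gaskets}, Invent. Math. 196 (2014), 589--650.

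\bibitem{Bow} B. H. Bowditch, {\it Geometrical finiteness for hyperbolic
groups}, J. Funct. Anal. 113 (1993), 245--317.

\bibitem{BS} M. Burger, P. Sarnak, {\it Ramanujan duals II}, Invent. Math.
106 (1991), 1--11.

\bibitem{CO} W. K. Chan, B.-K. Oh, {\it Representations of integral quadratic
polynomials}, arXiv:1208.6060.

\bibitem{DR} A. Degtyarev, S. Rams, {\it Periodic sharpness of Miyaoka's bound
for smooth rational curves}, arXiv:2512.06145.

\bibitem{Dol} I. Dolgachev, {\it Orbital counting of curves on algebraic
surfaces and sphere packings}, in: K3 surfaces and their moduli, Progr. Math.
315, Birkh\"auser, 2016.

\bibitem{GP} L. Gruson, C. Peskine, {\it Genre des courbes de l'espace
projectif II}, Ann. Sci. \'Ecole Norm. Sup. (4) 15 (1982), 401--418.

\bibitem{HKRS} S. Haag, C. Kertzer, J. Rickards, K. E. Stange, {\it The
local-global conjecture for Apollonian circle packings is false}, Ann. of
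Math. 200 (2024), 749--770.

\bibitem{Huy} D. Huybrechts, {\it Lectures on K3 surfaces}, Cambridge Univ.
Press, 2016.

\bibitem{Kik} K. Kikuta, {\it Geometrical finiteness for automorphism groups
via cone conjecture}, preprint, 2024.

\bibitem{Kne} M. Kneser, {\it Darstellungsmasse indefiniter quadratischer
Formen}, Math. Z. 77 (1961), 188--194.

\bibitem{Knu} A. L. Knutsen, {\it Smooth curves on projective K3 surfaces},
Math. Scand. 90 (2002), 215--231.

\bibitem{Kon} A. Kontorovich, {\it The local-global principle for integral
Soddy sphere packings}, arXiv:1208.5441.

\bibitem{Mal} A. V. Malyshev, {\it On the representation of integers by
positive quadratic forms}, Trudy Mat. Inst. Steklov. 65 (1962).

\bibitem{Mor} S. Mori, {\it On degrees and genera of curves on smooth quartic
surfaces in $\mathbb P^3$}, Nagoya Math. J. 96 (1984), 127--132.

\bibitem{Nik1} V. V. Nikulin, {\it Integral symmetric bilinear forms and some
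of their geometric applications}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979),
111--177.

\bibitem{Nik2} V. V. Nikulin, {\it K\"ahlerian K3 surfaces and Niemeier
lattices}, arXiv:1109.2879.

\bibitem{Nik3} V. V. Nikulin, {\it Elliptic fibrations on K3 surfaces}, Proc.
Edinb. Math. Soc. 57 (2014), 253--267.

\bibitem{OS} H. Oh, N. A. Shah, {\it Equidistribution and counting for orbits
of geometrically finite hyperbolic groups}, J. Amer. Math. Soc. 26 (2013),
511--562.

\bibitem{OM} O. T. O'Meara, {\it Introduction to quadratic forms}, Springer,
1963.

\bibitem{PP} J. Parkkonen, F. Paulin, {\it Counting common perpendicular arcs
in negative curvature}, Ergodic Theory Dynam. Systems 37 (2017), 900--938.

\bibitem{RS} S. Rams, M. Sch\"utt, {\it 24 rational curves on K3 surfaces},
arXiv:1907.04182.

\bibitem{SD} B. Saint-Donat, {\it Projective models of K3 surfaces}, Amer. J.
Math. 96 (1974), 602--639.

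\bibitem{Sar} P. Sarnak, {\it Letter to J. Lagarias about integral Apollonian
packings}, 2007.

\bibitem{Ste} H. Sterk, {\it Finiteness results for algebraic K3 surfaces},
Math. Z. 189 (1985), 507--513.

\bibitem{Sul1} D. Sullivan, {\it Entropy, Hausdorff measures old and new, and
limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984),
259--277.

\bibitem{Sul2} D. Sullivan, {\it Related aspects of positivity in Riemannian
geometry}, J. Differential Geom. 25 (1987), 327--351.

\bibitem{Weil} A. Weil, {\it Sur la th\'eorie des formes quadratiques},
Colloq. Th\'eorie des Groupes Alg\'ebriques (Bruxelles, 1962), 9--22.

\end{thebibliography}

\end{document}
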